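\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Gaussian Waves and Many Nodal Domains in Explicit Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge3$ we give an explicit family of $d$-regular expanders on which almost every Hecke eigenvector converges locally to the Gaussian wave of variance one and has $(c_d(\lambda)+o(1))n$ nodal domains. The same method gives, in every dimension, expanding sequences of closed hyperbolic manifolds on which almost every Hecke eigenfunction satisfies Berry's random wave conjecture. Neither the spaces nor the eigenfunctions are random.
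\end{abstract}

\section{Introduction}

Courant's theorem bounds the number of nodal domains of an eigenfunction from above. For chaotic systems, the true count is predicted by Berry's conjecture \cite{Berry} that an individual eigenfunction, viewed from a random point, looks like a Gaussian random wave. On a graph the objects being counted are the following.

\begin{definition}[Nodal domains]
A \emph{strong nodal domain} of a real function $f$ on the vertices of a graph is a connected component of the subgraph induced on $\{f>0\}$ or on $\{f<0\}$. \emph{Weak nodal domains} are defined in the same way from $\{f\ge0\}$ and $\{f\le 0\}$.
\end{definition}

Ganguly, McKenzie, Mohanty and Srivastava \cite{GMMS} found $n/\mathrm{polylog}(n)$ nodal domains in each eigenvector of a random $d$-regular graph with eigenvalue below $-2\sqrt{d-2}-\alpha$. They also pointed out how few lower bounds are known for any class of graphs. Berry's conjecture has since been established for bulk and extreme eigenvectors of random regular graphs \cite{HHW,HHY}. These proofs draw their Gaussians from the randomness of the graph. The conjecture itself, however, is about deterministic systems, and we know of no explicit family of bounded degree expanders for which it has been proved. This paper provides one.

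Fix $d\ge3$. Let $p\equiv3\pmod 4$ be prime, let $D$ be odd, and let $V$ be the space of homogeneous polynomials $v(x,y)$ of degree $D$ over $\F_p$. Define involutions of $V$ by
\begin{equation}\label{eq:gens}
\begin{aligned}
(s_0v)(x,y)&=v(y,x)+x^D-y^D,\\
(s_jv)(x,y)&=v\big(2jx+y,\ (1-4j^2)x-2jy\big),\qquad 1\le j\le d-1.
\end{aligned}
\end{equation}
Let $G_{p,D}$ be the $d$-regular graph on $n=p^{D+1}$ vertices that joins each $v$ to $s_0v,\dots,s_{d-1}v$. Its adjacency operator is $Af(v)=\sum_jf(s_jv)$.\footnote{As in Margulis's expanders \cite{Margulis}, of which these are a higher degree version, a vanishing fraction of the vertices carry loops or multiple edges.}

The group $H$ of linear substitutions of determinant $\pm1$ acts on $V$. Each orbit $Z\subset V$ gives a \emph{Hecke operator}
\begin{equation}\label{eq:hecke}
T_Zf(v)=\sum_{z\in Z}f(v+z).
\end{equation}
These operators are symmetric and commute with $A$ and with one another. As is usual in arithmetic quantum chaos \cite{RS,KR}, we study \emph{Hecke eigenbases}: real orthogonal bases of joint eigenvectors, each normalized to have mean square $1$. Any eigenvector of $A$ with a simple eigenvalue is automatically a joint eigenvector.

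\begin{theorem}\label{thm:main}
Fix $d\ge3$, and let $p,D\to\infty$ with $D\le p^{1/5}$. The graphs $G_{p,D}$ converge locally to the $d$-regular tree, and for large $p$ their nontrivial eigenvalues satisfy $|\lambda|\le d-c$, where $c=c(d)>0$. Every Hecke eigenbasis contains $n-o(n)$ vectors $f$ for which the following hold uniformly, with $\lambda$ denoting the eigenvalue of $f$.
\begin{enumerate}
\item For every fixed $R$, the law of $f$ on the ball of radius $R$ around a uniform vertex is within $o(1)$, in L\'evy--Prokhorov distance, of the law of the variance one Gaussian wave $\Lambda_\lambda$.
\item The number of nodal domains of $f$, weak or strong, is $(c_d(\lambda)+o(1))n$. The function $c_d$ is continuous, and is positive on $[-2\sqrt{d-1},2\sqrt{d-1})$.
\end{enumerate}
\end{theorem}

Here $c_d(\lambda)$ is the expected reciprocal size of the nodal domain of $\Lambda_\lambda$ containing the root. Thus the count is linear throughout the bulk of the spectrum, including at positive eigenvalues, with the constant predicted by the random wave model.

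Because the proof uses no randomness, it also applies to hyperbolic manifolds, including those of dimension at least three, which are rigid. The covers below come from affine actions similar to \eqref{eq:gens}, and their Hecke operators are given by \eqref{eq:hecke} on each fiber.

\begin{theorem}\label{thm:hyp}
Let $M$ be a closed hyperbolic surface, or a closed arithmetic hyperbolic manifold defined by a quadratic form, and let $m=\dim M$. There are finite covers $M_k$ of $M$ that have a uniform spectral gap, converge to $\HH^m$ in the Benjamini--Schramm sense, and have the following property.

Let $I\subset((m-1)^2/4,\infty)$ be a compact interval of positive length, and take any Hecke eigenbasis of each $M_k$. After a fraction $o(1)$ of the eigenfunctions with eigenvalue in $I$ is discarded, every sequence of the remaining ones with eigenvalues tending to $\lambda$, viewed from a uniformly random frame, converges in law in $C^\infty(\HH^m)$ to the variance one Gaussian wave with eigenvalue $\lambda$. Each remaining eigenfunction has $\Omega(\vol M_k)$ nodal domains.
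\end{theorem}

Theorem~\ref{thm:hyp} gives the conclusion of the level aspect Berry conjecture of Ab\'ert, Bergeron and Le Masson \cite{ABL} for almost all Hecke eigenfunctions of these covers.

Both theorems concern Hecke eigenbases and allow an exceptional set. The permutation representations involved are multiplicity free (Remark~\ref{rem:mult}), so the Hecke condition matters only when inequivalent representations share an eigenvalue. We do not rule out such coincidences. We also make no claim about the high energy limit on a fixed manifold.

\subsection{History and Related Work}

\noindent\emph{Random Graphs.}
Dekel, Lee and Linial \cite{DLL} observed numerically that eigenvectors of sparse random regular graphs have many nodal domains, and Elon \cite{Elon08} proposed the Gaussian wave as an explanation. Backhausz and Szegedy \cite{BS} proved convergence to a Gaussian wave of some variance in $[0,1]$, which is a main input to \cite{GMMS}. Dembo and McKenzie \cite{DM} extended this to other configuration models. Variance one is due to He, Huang and Yau \cite{HHY} at the edge and to He, Huang and Wang \cite{HHW} in the bulk.\\

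\noindent\emph{Deterministic Graphs and Manifolds.}
Berkolaiko \cite{Berk} gave a nodal lower bound that is effective for graphs with few independent cycles. For locally treelike graphs one has delocalization \cite{BL} and quantum ergodicity \cite{AL,An,BLS}, which concern only quadratic expressions in an eigenvector. Such graphs can have localized eigenvectors \cite{GS}. Gaussian limits are known for \emph{random} linear combinations, taken within a spectral window \cite{ABL} or within a large eigenspace of a transitive graph \cite{BuL}.\\

\noindent\emph{Mathematical Physics.}
The closest precedent for our method is Bourgain's derandomization \cite{Bou}, developed further in \cite{BW}. It shows that eigenfunctions of the flat torus with suitably flat Fourier coefficients obey the nodal law of Nazarov and Sodin \cite{NS}, because their frequencies satisfy few additive relations. The underlying central limit theorem goes back to Salem and Zygmund \cite{SZ}. On the torus, flatness has to be imposed by a choice inside a degenerate eigenspace. In our setting the eigenvalue equation forces it. Kurlberg and Rudnick \cite{KR} determined the value distribution of Hecke eigenfunctions of quantized cat maps at split primes, and found a semicircle law.

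\subsection{The fourth moment}

The mechanism can already be seen in one moment. We write $\E$ for the average over $V$.

\begin{prop}
Let $f:V\to\R$ satisfy $\E f^2=1$ and $\E f=0$. Suppose that four frequencies in the support of $\hat f$ sum to zero only when they cancel in pairs. Then $3-3\|\hat f\|_\infty^2\le\E f^4\le3$.
\end{prop}

\begin{proof}
Expand $f^4$ in characters. Each of the three pairings contributes $1$. Any two pairings overlap in terms of total weight $\sum_\chi|\hat f(\chi)|^4$, and no term belongs to all three, since $p$ is odd. Hence $\E f^4=3-3\sum_\chi|\hat f(\chi)|^4$.
\end{proof}

A Hecke eigenvector has its frequencies in a single orbit of $H$. This orbit has at most $2p^3$ points in a space of size $p^{D+1}$, so for large $D$ it should have no short additive relations. Moreover, $\hat f$ is itself an eigenvector of a locally treelike graph with phases on its edges, so its entries should be small.

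\subsection{Proof outline and organization}

Section~\ref{sec:prelim} collects notation and the results we quote. Section~\ref{sec:diss} shows by polynomial interpolation that most orbits have no short relations, and gives the resulting central limit theorem. Section~\ref{sec:flat} checks that the Fourier coefficients are small and identifies the covariance. These steps need $D\to\infty$, so expansion theorems for a fixed algebraic group \cite{SGV} do not suffice, and Section~\ref{sec:exp} proves a spectral gap that is uniform in $D$. Theorem~\ref{thm:main} is assembled in Section~\ref{sec:many}, and Theorem~\ref{thm:hyp} is proved in Section~\ref{sec:hyp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic definitions}

Let $V$ be a finite vector space over $\F_p$, with $p$ odd. We use the inner product $\langle f,g\rangle=\E f\bar g$. For $\chi\in V^*$ we put $e_\chi(v)=e^{2\pi i\chi(v)/p}$ and $\hat f(\chi)=\langle f,e_\chi\rangle$. The norms $\|\cdot\|_{\ell^q}$ are taken with respect to counting measure.

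Suppose a group $\Gamma$ acts on $V$ by affine maps. We write $h_\gamma$ for the linear part of $\gamma$, $H$ for the group of all linear parts, and $\pi(\gamma)f=f\circ\gamma^{-1}$. Representations are extended linearly to finitely supported functions on $\Gamma$. Note that
\begin{equation}\label{eq:monomial}
\pi(\gamma)e_\chi\ \text{ is a unimodular multiple of }\ e_{\chi h_\gamma^{-1}}.
\end{equation}
A \emph{block} is a subspace $W_O=\mathrm{span}\{e_\chi:\chi\in O\}$, where $O$ is an orbit of $\pm H$ on $V^*$. Blocks are invariant under $\Gamma$ and under complex conjugation. As $Z$ ranges over the orbits of $\pm H$ on $V$, the operators \eqref{eq:hecke} span the Fourier multipliers invariant under $\pm H$. Their joint eigenspaces are therefore exactly the blocks.

Let $\Gamma_d$ be the free product of $d$ groups of order two, with generators $s_0,\dots,s_{d-1}$ and word length $|\cdot|$. Joining $\gamma$ to each $s_j\gamma$ makes $\Gamma_d$ the $d$-regular tree, rooted at $1$. For $v\in V$, the map $\gamma\mapsto\gamma v$ is a covering onto the component of $v$ in $G_{p,D}$. The law in Theorem~\ref{thm:main} is that of $(f(\gamma v))_{|\gamma|\le R}$ for uniform $v$.

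\subsection{Group theory}

\begin{theorem}[Bourgain and Gamburd \cite{BG}]\label{thm:BG}
Let $\mu$ be a finitely supported symmetric probability measure on $\SL_2(\Z)$ whose support contains $1$ and generates a non-elementary subgroup. There is $\kappa>0$ such that for all large $p$, the support of $\mu$ generates $\SL_2(\F_p)$, and $\|\rho(\mu)\|\le1-\kappa$ for every nontrivial irreducible unitary representation $\rho$ of $\SL_2(\F_p)$.
\end{theorem}

\begin{lemma}[\cite{Gow,NP}]\label{lem:gowers}
Suppose every nontrivial irreducible complex representation of a finite group $H$ has dimension at least $k$. Then $S^3=H$ for every $S\subset H$ with $|S|>|H|/k^{1/3}$.
\end{lemma}

A \emph{$K$-approximate subgroup} is a symmetric set $S\ni1$ such that $S^2$ is covered by $K$ translates of $S$. Such a set satisfies $|S^j|\le K^{j-1}|S|$.

\begin{lemma}[Weighted Balog--Szemer\'edi--Gowers lemma {\cite[Section 1.4]{Tao}}]\label{lem:bsg}
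There is an absolute constant $C$ with the following property. Let $\nu$ be a symmetric probability measure on a finite group, and suppose $\|\nu*\nu\|_{\ell^2}\ge\|\nu\|_{\ell^2}/K$ with $K\ge2$. Then there are a $K^C$-approximate subgroup $S$ and an element $g$ with $|S|\le K^C\|\nu\|_{\ell^2}^{-2}$ and $\nu(gS)\ge K^{-C}$.
\end{lemma}

We also use Weil's bound: $|\E_{t\in\F_p}e^{2\pi iP(t)/p}|\le(\deg P)/\sqrt p$ for every polynomial $P$ over $\F_p$ with $0<\deg P<p$.

\subsection{Gaussian wave}

For $\lambda\in[-d,d]$, the spherical function $\omega_\lambda$ is defined by $\omega_\lambda(0)=1$, $\omega_\lambda(1)=\lambda/d$, and
\begin{equation}\label{eq:rec}
(d-1)\omega_\lambda(r+1)=\lambda\omega_\lambda(r)-\omega_\lambda(r-1)\qquad(r\ge1).
\end{equation}
The average of a $\lambda$-eigenfunction of the tree over a sphere of radius $r$ equals $\omega_\lambda(r)$ times its value at the center. The \emph{Gaussian wave} $\Lambda_\lambda$ is the centered Gaussian process on the tree whose covariance at distance $r$ is $\omega_\lambda(r)$ \cite{Elon09}. Its law is continuous in $\lambda$.

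\section{Dissociated orbits give Gaussian values}\label{sec:diss}

\begin{definition}
A frequency $\chi\in V^*$ is \emph{$k$-dissociated} if $\sum_{i=1}^t n_i\,\chi h_i\ne0$ whenever $t\ge1$, the elements $h_i\in H$ are distinct up to sign, and the $n_i$ are nonzero integers with $\sum|n_i|\le k$.
\end{definition}

This property depends only on the orbit $\pm\chi H$, so we may also speak of $k$-dissociated blocks. The next lemma is stated so as to cover both the graphs and the manifolds.

\begin{lemma}\label{lem:diss}
Let $X$ be the projective line, or a smooth projective quadric of positive dimension, over $\F_p$. Let $V$ be the space of forms of degree $D$ restricted to $X$. Suppose $H$ is induced by a group of linear substitutions preserving $X$, in which no element other than $\pm1$ acts trivially on $X$. For $k<p$, the fraction of $\chi\in V^*$ that are not $k$-dissociated is at most
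\[
(2|H|+1)^k\,p^{-\lfloor(D+1)/k\rfloor}.
\]
\end{lemma}

\begin{proof}
There are at most $(2|H|+1)^k$ operators $\xi=\sum_{i\le t}n_ih_i$ to consider. For each of them, the fraction of $\chi$ with $\chi\xi=0$ is $p^{-\mathrm{rank}\,\xi}$. So it suffices to show that $\mathrm{rank}\,\xi\ge r:=\lfloor(D+1)/k\rfloor$, and we may do this over $\overline\F_p$.

Write $(h_iv)(z)=v(zg_i)$. The $g_i$ induce distinct automorphisms of the irreducible variety $X$. We can therefore choose vectors $z_1,\dots,z_r$, representing points of $X$, such that the $rt\le D+1$ points $z_ag_i$ are projectively distinct. A product of $D$ linear forms can be made to vanish at all of these points except any prescribed one. Hence a form of degree $D$ can take arbitrary values at the vectors $z_ag_i$. Since $n_1\neq0$ in $\F_p$, the map
\[
v\longmapsto\big((\xi v)(z_a)\big)_{a\le r}=\Big(\sum_in_iv(z_ag_i)\Big)_{a\le r}
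\]
is onto $\overline\F_p^{\,r}$.
\end{proof}

In particular, suppose that $p,D\to\infty$ while $|H|\le p^{O(1)}$. We can then let $k\to\infty$ so slowly that a fraction $1-o(1)$ of the frequencies are $k$-dissociated.

\begin{lemma}\label{lem:clt}
Consider a sequence of real functions $g$, each lying in a $k$-dissociated block. If $k\to\infty$, $\|\hat g\|_\infty\to0$ and $\E g^2\to\sigma^2$, then the law of $g(v)$ for uniform $v$ converges to $N(0,\sigma^2)$.
\end{lemma}

\begin{proof}
Choose one frequency from each pair $\pm\chi$ in the block, and call the resulting set $O_+$. Then $g=\sum_{\chi\in O_+}2\,\mathrm{Re}(\hat g(\chi)e_\chi)$. Let $Y$ be the same sum with each $e_\chi$ replaced by an independent uniform point of the unit circle.

If $\sum|n_\chi|\le k$, dissociation shows that $\E\prod_{\chi\in O_+}e_\chi^{n_\chi}$ vanishes unless every $n_\chi$ is zero. So $g$ and $Y$ have the same first $k$ moments. The summands of $Y$ are independent, centered and uniformly small, so $Y$ converges to $N(0,\sigma^2)$. By Hoeffding's inequality $Y$ is uniformly subgaussian, so its moments converge as well. The method of moments completes the proof.
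\end{proof}

\section{Flatness and covariance}\label{sec:flat}

In this section $\Gamma=\Gamma_d$ acts by \eqref{eq:gens}. The linear part of $s_j$ is the substitution $(x,y)\mapsto(x,y)r_j$, where
\[
r_j=\begin{pmatrix}2j&1-4j^2\\1&-2j\end{pmatrix},\qquad r_j^2=1,\qquad\det r_j=-1\qquad(0\le j\le d-1).
\]

\begin{lemma}\label{lem:free}
Fix $\gamma\ne1$. The corresponding product of the integer matrices $r_j$ is not scalar. For large $p$ we have $h_\gamma\ne\pm1$, and $\gamma$ fixes at most $n/p$ vertices.
\end{lemma}

\begin{proof}
The matrix $r_j$ acts on $\R\cup\{\infty\}$ by $t\mapsto2j+1/(t-2j)$. This map sends the complement of $[2j-1,2j+1]$ into $(2j-1,2j+1)$. These open intervals are disjoint, so a nonempty reduced word sends $\infty$ into one of them, and is not scalar. It remains nonscalar modulo any large $p$. It then moves the line spanned by the $D$th power of some linear form, so $h_\gamma$ is not scalar. The fixed points of $\gamma$ therefore lie in a proper affine subspace.
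\end{proof}

Lemma~\ref{lem:free} shows that $G_{p,D}$ converges locally to the tree. The next lemma is a qualitative form of the delocalization theorem of \cite{BL}, applied in frequency space.

\begin{lemma}\label{lem:flat}
As $p\to\infty$, we have $\|\hat f\|_\infty\to0$ uniformly over all normalized eigenvectors $f$ of $A$ that lie in a $2$-dissociated block.
\end{lemma}

\begin{proof}
Let $\chi$ be $2$-dissociated and fix $\gamma\ne1$. For large $p$, Lemma~\ref{lem:free} gives $\chi h_\gamma^{-1}\neq\chi$, so $\langle\pi(\gamma)e_\chi,e_\chi\rangle=0$ by \eqref{eq:monomial}. Hence for each fixed $j$ and large $p$, the moment $\langle A^je_\chi,e_\chi\rangle$ equals the number of closed walks of length $j$ at the root of the tree.

The spectral measure of $A$ at $e_\chi$ thus converges weakly, uniformly in $\chi$, to the Kesten--McKay law. That law has no atoms, so the largest atom of the spectral measure tends to zero. Its atom at the eigenvalue of $f$ has mass at least $|\hat f(\chi)|^2$.
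\end{proof}

To identify the covariance we need quantum ergodicity for the operators $\pi(w)$. Statements of this kind are known \cite{An,BLS}, and we include a short proof of the case required. Lemma~\ref{lem:radial} is the analogue of Pytlik's theorem for free groups \cite{Pyt}. The operators in its proof are modeled on those of \cite{An}.

\begin{lemma}\label{lem:radial}
Let $a=\sum_js_j\in\R[\Gamma_d]$. If $\xi\in\ell^2(\Gamma_d)$ satisfies $a\xi=\xi a$, then $\xi(\gamma)$ depends only on $|\gamma|$.
\end{lemma}

\begin{proof}
Let $\xi_r$ be the restriction of $\xi$ to words of length $r$. Given a function $\phi$ on words of length $r$, define $L\phi$ and $R\phi$ on words of length $r+1$ by deleting the first or the last letter, respectively, and then applying $\phi$. Put $\nabla=L-R$. On words of length $r+1$, the hypothesis reads
\begin{equation}\label{eq:wave}
\nabla\xi_r+\nabla^*\xi_{r+2}=0.
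\end{equation}
On words of length at least $1$ we have $L^*L=R^*R=d-1$. On words of length at least $2$ we have $L^*R=RL^*$, and therefore
\[
\nabla^*\nabla-\nabla\nabla^*=(d-1-LL^*)+(d-1-RR^*)\succeq0 .
\]
With \eqref{eq:wave} this gives $\|\nabla\xi_{r+2}\|_{\ell^2}\ge\|\nabla^*\xi_{r+2}\|_{\ell^2}=\|\nabla\xi_r\|_{\ell^2}$. These norms tend to zero because $\xi\in\ell^2$, so they all vanish.

Thus $\xi_r$ takes the same value on all segments of length $r$ in any reduced word. Since $d\ge3$, any two words $z,z'$ of length $r$ occur in a reduced word of the form $zs_jz'$.
\end{proof}

\begin{lemma}\label{lem:qe}
For every fixed $w\in\Gamma_d$ and every orthonormal eigenbasis of $A$,
\[
\frac1n\sum_f\big|\langle\pi(w)f,f\rangle-\omega_{\lambda_f}(|w|)\big|^2\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $u\in\R[\Gamma_d]$ be the average of the words of length $|w|$, so that $\pi(u)f=\omega_{\lambda_f}(|w|)f$. By Lemma~\ref{lem:radial}, every element of $\ell^2(\Gamma_d)$ orthogonal to all commutators $ab-ba$ with $b\in\R[\Gamma_d]$ is radial. Since $w-u$ is orthogonal to the radial functions, for each $\epsilon>0$ there is a $b$ such that $y=w-u-(ab-ba)$ has $\|y\|_{\ell^2}\le\epsilon$.

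A commutator with $A$ has zero expectation in each eigenvector. The expression in the lemma therefore equals $\frac1n\sum_f|\langle\pi(y)f,f\rangle|^2$, which is at most $\frac1n\tr(\pi(y)^*\pi(y))$. By Lemma~\ref{lem:free} this tends to $\|y\|_{\ell^2}^2\le\epsilon^2$.
\end{proof}

\section{Spectral gap bounds}\label{sec:exp}

The goal of this section is the following criterion, whose constants do not depend on $\dim V$. The proof combines a differencing idea of Lindenstrauss and Varj\'u \cite{LV}, the flattening method of \cite{BG,SGV}, and a trace bound in the style of Sarnak and Xue \cite{SX}.

\begin{prop}\label{prop:gap}
Let $\mu$ be a finitely supported symmetric probability measure on a group $\Gamma$, whose support contains $1$ and generates $\Gamma$. Fix $\kappa\in(0,1)$ and $a>0$. There is $c>0$ such that the following holds for all large $p$. Suppose $\Gamma$ acts affinely on a finite $\F_p$-space $V$, and:
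\begin{description}
\item[Linear expansion:] $|H|\le p^a$, and every nontrivial irreducible unitary representation $\rho$ of $H$ has $\dim\rho\ge\sqrt p$ and $\|\rho(\mu)\|\le1-\kappa$.
\item[Small bias:] $|\E_{h\in H}\,e_\chi(hv)|\le p^{-1/4}$ for all $\chi\ne0$ and $v\ne0$.
\item[Fixed points:] $\Gamma$ has no fixed point in $V$, but every group of affine maps that projects isomorphically onto $H$ has one.
\end{description}
Then $\pi(\mu)$ has norm at most $1-c$ on functions of mean zero.
\end{prop}

We assume these hypotheses in the next two lemmas. By small bias, $H$ fixes no nonzero vector. Applying the dimension bound to the permutation representation on an orbit, we get
\begin{equation}\label{eq:orbit}
|Hz|\ge\sqrt p\qquad\text{for all }z\in V\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem:spread}
There is $C=C(\mu,\kappa)$ such that $\mu^{*k}\{\gamma:\gamma x=y\}\le p^{-1/10}$ for all $x,y\in V$ and all $k\ge C\log p$.
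\end{lemma}

\begin{proof}
Put $\epsilon=\kappa/40$. Let $\eta\ge0$ satisfy $\|\eta\|_{\ell^2}=1$ and $\|\eta\|_{\ell^1}\le p^{1/10}$. We claim that $\|\pi(s)\eta-\eta\|_{\ell^2}>\epsilon$ for some $s$ in the support of $\mu$. Suppose not, and set
\[
\Phi(z)=\Big(\sum_{x-y=z}\eta(x)^2\eta(y)^2\Big)^{1/2}.
\]
Then $\|\Phi\|_{\ell^2}=1$ and $\|\Phi\|_{\ell^1}\le p^{1/5}$. For $s$ in the support of $\mu$, the triangle inequality gives
\[
\|\Phi\circ h_s^{-1}-\Phi\|_{\ell^2}\le\|\pi(s)\eta\otimes\pi(s)\eta-\eta\otimes\eta\|_{\ell^2}\le2\epsilon.
\]
By linear expansion, $\Phi$ is within $2\epsilon/\kappa$ of its $H$-average $\bar\Phi$. By \eqref{eq:orbit},
\[
\sum_{z\ne0}\bar\Phi(z)^2\le p^{-1/2}\|\Phi\|_{\ell^1}^2\le p^{-1/10}.
\]
Hence $\max\eta\ge\Phi(0)\ge1-2\epsilon/\kappa-p^{-1/20}\ge0.9$. So $\eta$ is at least $0.9$ at one point and less than $0.5$ elsewhere. Some $s$ in the support of $\mu$ moves that point, and then $\|\pi(s)\eta-\eta\|_{\ell^2}\ge0.4$. This contradiction proves the claim.

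Let $\mu_0$ be the smallest positive value of $\mu$. Since $\mu(1)>0$, the claim yields
\[
\|\pi(\mu)\eta\|_{\ell^2}^2=1-\tfrac12\sum_{s,t}\mu(s)\mu(t)\|\pi(s)\eta-\pi(t)\eta\|_{\ell^2}^2\le1-\mu_0^2\epsilon^2 .
\]
Apply this to multiples of the probability vectors $\pi(\mu)^k\delta_x$. Their $\ell^2$ norms never increase, and they shrink by a constant factor at each step until they fall below $p^{-1/10}$.
\end{proof}

Let $\nu$ be the image of $\mu^{*k}$ in $V\rtimes H$. We choose $k=O(\log p)$ large enough that Lemma~\ref{lem:spread} applies and that each coset of $V$ has $\nu$-measure at most $2/|H|$. The latter is possible by linear expansion.

\begin{lemma}\label{lem:flatten}
There is an absolute constant $\delta\in(0,1/4)$ such that $\|\nu*\nu\|_{\ell^2}^2\le p^{-\delta}/|H|$.
\end{lemma}

\begin{proof}
Suppose not. Then $p^{-\delta}/|H|<\|\nu*\nu\|_{\ell^2}^2\le\|\nu\|_{\ell^2}^2\le2/|H|$. Put $K=p^{1/100}$. If $\delta$ is small enough, Lemma~\ref{lem:bsg} provides a $K$-approximate subgroup $S$ and an element $g$ with $|S|\le K|H|$ and $\nu(gS)\ge1/K$.

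The projection of $S$ to $H$ has at least $|H|/(2K)$ elements, so $S^3$ projects onto $H$ by Lemma~\ref{lem:gowers}. Consequently
\[
|S^{15}\cap V|\cdot|H|\le|S^{18}|\le K^{18}|H|<\sqrt p\,|H|.
\]
If $S^9$ contained a nonzero translation, conjugating it by $S^3$ would place its whole $H$-orbit in $S^{15}$, contrary to \eqref{eq:orbit}. So $S^9\cap V$ is trivial.

It follows that $S^3$ projects bijectively onto $H$. Given $b_1,b_2\in S^3$, let $b_3\in S^3$ have the same projection as $b_1b_2$. Then $b_1b_2b_3^{-1}\in S^9\cap V$, so $b_1b_2=b_3$. Thus $S^3$ is a subgroup, and by hypothesis it fixes a point $x$. Every element of $gS$ sends $x$ to $gx$, so Lemma~\ref{lem:spread} gives $1/K\le p^{-1/10}$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Fix $\chi\ne0$, and let $\rho$ be the representation of $V\rtimes H$ induced from the character $\bar e_\chi$ of $V$. It contains a copy of $\mathrm{span}\{e_{\chi h}:h\in H\}$. Its character vanishes outside $V$ and equals $\sum_h\bar e_\chi(hz)$ at $z\in V$.

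The measure $\nu'=\nu*\nu$ also gives each coset of $V$ mass at most $2/|H|$. Separating the terms $g=g'$ from the rest, and using small bias, we obtain
\[
\|\rho(\mu)\|^{4k}\le\sum_{g,g'}\nu'(g)\nu'(g')\tr\rho(g^{-1}g')\le|H|\,\|\nu'\|_{\ell^2}^2+\frac2{|H|}\cdot|H|p^{-1/4}\le3p^{-\delta}.
\]
Since $k=O(\log p)$, this gives $\|\rho(\mu)\|\le1-c$.
\end{proof}

Small bias will be verified by the following lemma.

\begin{lemma}\label{lem:bias}
Suppose that $H$ acts irreducibly on $V$, that $\dim V\le p$, and that $u\in H\setminus\{1\}$ is unipotent. For $\chi\ne0$ and $v\ne0$, the function $P(g,g')=\chi(g(u-1)g'v)$ is not identically zero on $H^2$, and
\[
|\E_{h}\,e_\chi(hv)|\le\Pr_{g,g'}[P(g,g')=0]+\frac{\dim V}{\sqrt p}.
\]
\end{lemma}

\begin{proof}
The vectors $g'v$ span $V$ and the functionals $\chi g$ span $V^*$, which gives the first claim. For the second, note that $u^p=1$, and write $h=gu^tg'$ with $g,g'\in H$ and $t\in\F_p$ independent and uniform. Then
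\[
\chi(gu^tg'v)=\sum_{j<\dim V}\binom tj\chi\big(g(u-1)^jg'v\big)
\]
is a polynomial in $t$ of degree less than $\dim V$. Its values at $1$ and $0$ differ by $P(g,g')$. Weil's bound applies whenever this difference is nonzero.
\end{proof}

\begin{lemma}\label{lem:expander}
If $p$ is large and $D\le p^{1/5}$, then the nontrivial eigenvalues of $G_{p,D}$ satisfy $|\lambda|\le d-c(d)$, with $c(d)>0$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:gap} to the subgroup of even words in $\Gamma_d$, with $\mu$ the law of $s_is_j$ for independent uniform $i,j$. Then $\pi(\mu)=A^2/d^2$.

\emph{Linear expansion.} The even subgroup is free of rank $d-1$, and it embeds in $\SL_2(\Z)$ by Lemma~\ref{lem:free}. So Theorem~\ref{thm:BG} applies, and the group of linear parts is $\SL_2(\F_p)$. The nontrivial irreducible representations of this group have dimension at least $(p-1)/2$.

\emph{Small bias.} Since $D<p$, the action of $\SL_2(\F_p)$ on $V$ is irreducible. Consider a polynomial of degree at most $D$ in the matrix entries that is not identically zero on $\SL_2(\F_p)$. On the dense chart $g_{11}\ne0$, substitute $g_{22}=(1+g_{12}g_{21})/g_{11}$ and multiply by $g_{11}^D$. The result is a nonzero polynomial of degree at most $2D$ in three variables. The original polynomial therefore has at most $(2D+1)p^2$ zeros, a fraction at most $4D/p$ of the group. Applying this in $g$ and in $g'$, Lemma~\ref{lem:bias} bounds the bias by $8D/p+(D+1)/\sqrt p\le p^{-1/4}$.

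\emph{Fixed points.} The matrix $r_1r_2$ has trace $-2$ and determinant $1$. As $D$ is odd, all eigenvalues of the linear map $s_1s_2$ equal $-1$, so its only fixed point is $0$. But $s_0s_1$ sends $0$ to $x^D-y^D$. Finally, a group of affine maps that projects isomorphically onto $\SL_2(\F_p)$ has a central element $v\mapsto-v+b$. The unique fixed point $b/2$ of this element is fixed by the whole group.
\end{proof}

The proof also shows that for large $p$ the linear parts of $\Gamma_d$ form the group $H$ of the introduction.

\begin{remark}[Multiplicity one]\label{rem:mult}
Suppose $V$ is irreducible and the hypothesis on fixed points holds. The translations in the image of $\Gamma$ form an $H$-invariant subspace, which is nonzero by that hypothesis. So every translation occurs. The spaces $\mathrm{span}\{e_{\chi h}:h\in H\}$ are then irreducible and pairwise inequivalent, and the Hecke operators span all real symmetric operators commuting with $\Gamma$. This applies to both of our constructions. In a Cayley graph or a normal cover, by contrast, each irreducible representation is repeated as often as its dimension, which leaves room to choose eigenfunctions at random as in \cite{BuL}.
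\end{remark}

\section{Many nodal domains in explicit expanders}\label{sec:many}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Local convergence and expansion follow from Lemmas~\ref{lem:free} and~\ref{lem:expander}.

\paragraph{Proof of item 1.}
Since $p\equiv3\pmod4$, the only scalar matrices of determinant $\pm1$ are $\pm1$. So Lemma~\ref{lem:diss} applies, with $|H|\le2p^3$. A Hecke eigenbasis has exactly $|O|$ vectors in the block $W_O$. By Lemmas~\ref{lem:diss} and~\ref{lem:qe}, we can choose $k\to\infty$ so slowly that $n-o(n)$ basis vectors $f$ lie in a $k$-dissociated block and satisfy
\[
|\langle\pi(w)f,f\rangle-\omega_{\lambda_f}(|w|)|\le1/k\qquad\text{for all }|w|\le k.
\]
Call these vectors good. By compactness, it suffices to consider a sequence of good vectors whose eigenvalues converge to some $\lambda$.

Fix real numbers $t_\gamma$, finitely many of them nonzero, and let $g(v)=\sum_\gamma t_\gamma f(\gamma v)$. The function $g$ lies in the same block as $f$. By \eqref{eq:monomial} and Lemma~\ref{lem:flat}, $\|\hat g\|_\infty\le\|\hat f\|_\infty\sum|t_\gamma|\to0$. Also
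\[
\E g^2=\sum_{\gamma,\gamma'}t_\gamma t_{\gamma'}\langle\pi(\gamma'\gamma^{-1})f,f\rangle\longrightarrow\sum_{\gamma,\gamma'}t_\gamma t_{\gamma'}\,\omega_\lambda(|\gamma'\gamma^{-1}|).
\]
By Lemma~\ref{lem:clt}, $g$ converges in law to $\sum t_\gamma\Lambda_\lambda(\gamma)$. Item 1 follows from the Cram\'er--Wold theorem.

\paragraph{Proof of item 2.}
For a function $F$ on the tree, let $C(F)$ be the strong nodal domain containing the root. Put $\phi_T(F)=1/|C(F)|$ if this domain exists and has at most $T$ vertices, and $\phi_T(F)=0$ otherwise. The function $\phi_T$ depends on a finite ball, and is continuous wherever $F$ has no zero in that ball. Since $\Lambda_\lambda$ almost surely has no zeros, $\E\phi_T(\Lambda_\lambda)$ is continuous in $\lambda$. It differs by at most $1/T$ from
\[
c_d(\lambda):=\E\frac1{|C(\Lambda_\lambda)|},
\]
so $c_d$ is continuous too.

By item 1 and local convergence, $f$ has $(\E\phi_T(\Lambda_\lambda)+o(1))n$ strong nodal domains with at most $T$ vertices. It has at most $n/T$ larger ones. Letting $T\to\infty$ gives the count of strong domains.

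Item 1 also shows that $f$ has $o(n)$ zeros. A weak domain containing no zero is a strong domain, and a strong domain adjacent to no zero is a weak domain. So the two counts differ by $o(n)$.

It remains to show that $c_d(\lambda)>0$ for $-2\sqrt{d-1}\le\lambda<2\sqrt{d-1}$. We first find $r$ with $\omega_\lambda(r)<0$. If $\lambda<0$, take $r=1$. Otherwise write $\lambda=2\sqrt{d-1}\cos\theta$ with $0<\theta\le\pi/2$. By \eqref{eq:rec}, $(d-1)^{r/2}\omega_\lambda(r)=\alpha\cos(r\theta+\beta)$ for some $\alpha>0$ and $\beta\in\R$, and this is negative for some $r$.

Now write $\Lambda_\lambda(\gamma)=\omega_\lambda(|\gamma|)\Lambda_\lambda(1)+\Lambda'(\gamma)$, where $\Lambda'$ is independent of the root value $\Lambda_\lambda(1)$. Given $\Lambda'$, any sufficiently large root value makes $\Lambda_\lambda$ negative on the whole sphere of radius $r$. So $C(\Lambda_\lambda)$ is finite with positive probability.
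\end{proof}

\section{Gaussian waves on hyperbolic manifolds}\label{sec:hyp}

In this section $\omega_\lambda(x,y)$ denotes the spherical function of $\HH^m$, and the Gaussian wave is the centered Gaussian field with this covariance. Write $\lambda=(m-1)^2/4+s^2$ with $s>0$. As the distance $r$ tends to infinity,
\begin{equation}\label{eq:sph}
\omega_\lambda=e^{-(m-1)r/2}\big(\alpha\cos(sr+\beta)+o(1)\big),\qquad\alpha\ne0.
\end{equation}
In particular $\omega_\lambda$ changes sign and is not square integrable.

\subsection{The covers}

First let $M$ be defined by a quadratic form $Q$ in $m+1$ variables over a totally real field with ring of integers $\mathcal O$. After passing to a finite cover, we may assume the following.
\begin{itemize}
\item $M=\Gamma\backslash\HH^m$, where $\Gamma\subset\SO(Q,\mathcal O)$ is torsion free and lies in the image of an arithmetic subgroup of $\Spin(Q)$.
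\item $M$ contains an embedded, two-sided, nonseparating totally geodesic hypersurface $\Sigma$, which lifts to the kernel of a linear form $\ell$ over $\mathcal O$ \cite{Mil,Lub}.
\end{itemize}
Then $\Gamma$ is an HNN extension of $\Gamma_0=\pi_1(M\setminus\Sigma)$ along $\pi_1\Sigma$, with stable letter $\tau$. The subgroup $\pi_1\Sigma$ fixes $\ell$, and $\Gamma_0$ is Zariski dense in $\SO(Q)$ \cite[Section 5]{JM}.

Fix $D\ge1$ and a prime of $\mathcal O$ with residue field $\F_p$. Let $V$ be the space of forms of degree $D$ over $\F_p$, modulo multiples of $Q$. Let $\Gamma_0$ act on $V$ by substitution, and let $\tau$ act by first adding $\ell^D$ and then substituting. Translation by $\ell^D$ commutes with $\pi_1\Sigma$, so the HNN relations hold and we obtain an affine action of $\Gamma$. This is a finite field version of the bending cocycle of Johnson and Millson \cite{JM}. Set
\[
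M_V=\Gamma\backslash(\HH^m\times V).
\]

We check the hypotheses of Proposition~\ref{prop:gap}, for a fixed $\mu$, when $p$ is large in terms of $D$. In characteristic zero, forms modulo $Q$ are the harmonic polynomials, on which $\Gamma_0$ acts absolutely irreducibly. By Burnside's theorem this persists modulo almost every prime. By strong approximation, $H$ is the image of $\Spin(Q,\F_p)$.

\emph{Linear expansion.} The dimension bound is due to Landazuri and Seitz \cite{LS}. The gap is property $(\tau)$ for congruence quotients \cite{Clo}. The constants $a$ and $\kappa$ do not depend on $D$.

\emph{Small bias.} The function $P$ of Lemma~\ref{lem:bias} is a nonzero regular function of degree $O_D(1)$ on the geometrically irreducible variety $\Spin(Q)^2$. By the Lang--Weil estimates it vanishes on a fraction $O_D(1/p)$ of the $\F_p$-points. So the bias is $O_D(p^{-1/2})$.

\emph{Fixed points.} The only point fixed by $\Gamma_0$ is $0$, and $\tau$ moves it. The other requirement says that $H^1(H,V)=0$. By Nori \cite[Theorem E]{Nori}, this holds for every group acting faithfully and semisimply on $V$ once $p$ is large in terms of $\dim V$.

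\medskip
Choose one such prime for each $D$, with $p\to\infty$ as $D\to\infty$. The resulting $M_V$ are the covers $M_k$ of Theorem~\ref{thm:hyp}. Their Schreier graphs are expanders by Proposition~\ref{prop:gap}. Hence they are connected and have a uniform spectral gap \cite{Bro}.

A fixed $\gamma\ne1$ eventually acts nontrivially on the quadric $Q=0$ over $\overline\F_p$. So, eventually,
\begin{equation}\label{eq:faithful}
h_\gamma\ne\pm1\qquad\text{and}\qquad\Pr_v[\gamma v=v]\le1/p.
\end{equation}
This gives Benjamini--Schramm convergence to $\HH^m$. Lemma~\ref{lem:diss} also applies.

An arbitrary closed hyperbolic surface has a finite cover homeomorphic to an arithmetic surface as above. We give that cover the same actions of the fundamental group. The rest of the argument uses only \eqref{eq:faithful} and Lemma~\ref{lem:diss}, neither of which involves the metric.

\subsection{The covariance}

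Functions on $M_V$ are functions on $\HH^m\times V$ with $f(\gamma x,\gamma v)=f(x,v)$. A Hecke eigenfunction is a real Laplace eigenfunction of mean square $1$ such that all the functions $f(x,\cdot)$ lie in one block. Its covariance kernel is
\[
K_f(x,y)=\E_vf(x,v)f(y,v).
\]
The next lemma is a form of the quantum ergodicity theorem of \cite{ABL}. We prove it by an extremality argument in the manner of Zelditch \cite{Zel}. The input is a theorem of Cowling and Steger \cite{CS}: an irreducible unitary representation of $\SO_0(m,1)$ that is not square integrable remains irreducible on every lattice.

\begin{lemma}\label{lem:hypqe}
Fix $\epsilon>0$ and a compact set $B\subset\HH^m$. Every real eigenbasis of $M_V$ has $\Theta(\vol M_V)$ members with eigenvalue in $I$. All but $o(\vol M_V)$ of these satisfy $|K_f-\omega_{\lambda_f}|\le\epsilon$ on $B\times B$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of pairs $(\lambda,K)$ in which $\lambda\ge0$ and $K$ is a real, $\Gamma$-invariant, positive semidefinite kernel on $\HH^m$ that is a $\lambda$-eigenfunction in each variable, with $K(x,x)$ of average $1$ over $M$. Give $\mathcal K$ the topology of locally uniform convergence. By elliptic estimates, $|K|\le C(1+\lambda)^m$, and the part of $\mathcal K$ over any compact set of eigenvalues is compact. Put
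\[
\sigma_V=\frac1{\vol M_V}\sum_f\delta_{(\lambda_f,K_f)}.
\]

Let $k_t$ be the heat kernel of $\HH^m$. Expand the heat kernel of $M_V$ at $((x,v),(y,v))$ in eigenfunctions, and average over $v$. By \eqref{eq:faithful} and dominated convergence,
\[
\int e^{-t\lambda}K(x,y)\,d\sigma_V=\sum_{\gamma\in\Gamma}\Pr_v[\gamma v=v]\,k_t(x,\gamma y)\longrightarrow k_t(x,y)=\int e^{-t\lambda}\omega_\lambda(x,y)\,d\mathrm{Pl}(\lambda).
\]
Here $\mathrm{Pl}$ is the Plancherel measure, which is absolutely continuous and has positive density on $I$.

Averaging over $x=y\in M$ shows that $\int e^{-t\lambda}d\sigma_V$ is bounded for each $t>0$. We may therefore pass to a vague subsequential limit $\sigma$, and the integrals above converge to the corresponding integrals against $\sigma$. By uniqueness of Laplace transforms, the $\lambda$-marginal of $\sigma$ is $\mathrm{Pl}$, and for almost every $\lambda$ the conditional law $\sigma_\lambda$ of $K$ has mean $\omega_\lambda$.

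Fix such a $\lambda$, and write $\omega_\lambda(x,y)=\langle u_x,u_y\rangle$, where the vectors $u_x$ span the spherical representation with eigenvalue $\lambda$. This representation is irreducible, and it is not square integrable by \eqref{eq:sph}. For any measurable set $E$ of kernels, $\int_EK\,d\sigma_\lambda$ lies between $0$ and $\omega_\lambda$ in the positive semidefinite order. So it equals $\langle Tu_x,u_y\rangle$ for a bounded operator $T$, and $T$ commutes with $\Gamma$.

By the theorem of Cowling and Steger, $T$ is a scalar, and the normalization of $K$ shows that this scalar is $\sigma_\lambda(E)$. Since $E$ was arbitrary, $K=\omega_\lambda$ almost surely under $\sigma_\lambda$. Thus every subsequential limit of $\sigma_V$ is the image of $\mathrm{Pl}$ under $\lambda\mapsto(\lambda,\omega_\lambda)$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}

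Let $\mathcal D\subset\HH^m$ be a bounded fundamental domain for $\Gamma$. The heat trace at time $1$ on the functions belonging to a block $W_O$ is at most
\[
\int_{\mathcal D}\sum_\gamma k_1(x,\gamma x)\,\big|\tr(\pi(\gamma)|_{W_O})\big|\,dx\le C|O|.
\]
So this block contributes $O_I(|O|)$ eigenvalues to $I$. By Lemmas~\ref{lem:diss} and~\ref{lem:hypqe}, we can discard a fraction $o(1)$ of the Hecke eigenfunctions with eigenvalue in $I$ so that the rest lie in $k$-dissociated blocks, with $k\to\infty$, and satisfy $K_f-\omega_{\lambda_f}\to0$ locally uniformly. Take a sequence of the remaining eigenfunctions with $\lambda_f\to\lambda$.

\paragraph{Flatness.}
Write $f(x,v)=\sum_\chi c_\chi(x)e_\chi(v)$. Each $c_\chi$ is a $\lambda_f$-eigenfunction on $\HH^m$, and
\[
|c_\chi(\gamma x)|=|c_{\chi h_\gamma}(x)|,\qquad\sum_\chi\int_{\mathcal D}|c_\chi|^2=\vol M.
\]
Fix $x$ and $R$, and cover the ball $B(x,R)$ by finitely many tiles $\gamma\mathcal D$. For $\chi$ in the block of $f$, the corresponding frequencies $\chi h_\gamma$ are eventually distinct, by \eqref{eq:faithful} and dissociation. The mean value property and the Cauchy--Schwarz inequality on each sphere then give
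\[
|c_\chi(x)|^2\int_{B(x,R)}\omega_{\lambda_f}(x,y)^2\,dy\le\int_{B(x,R)}|c_\chi|^2\le\vol M.
\]
Since $R$ is arbitrary and $\omega_\lambda$ is not square integrable, $\max_\chi|c_\chi(x)|\to0$.

\paragraph{Convergence.}
The view of $f$ from a uniform frame of $M_V$ is $F(x)=f(gx,v)$, where $g$ is uniform in a fixed bounded fundamental domain for $\Gamma$ in $\SO_0(m,1)$, and $v$ is uniform in $V$. Condition on $g$, and fix finitely many points $x_i$ and real numbers $t_i$. The function $v\mapsto\sum_it_if(gx_i,v)$ lies in the block of $f$, and its Fourier coefficients tend to zero uniformly. Its mean square is
\[
\sum_{i,j}t_it_jK_f(gx_i,gx_j)\longrightarrow\sum_{i,j}t_it_j\,\omega_\lambda(x_i,x_j).
\]
By Lemma~\ref{lem:clt}, and dominated convergence in $g$, the finite dimensional laws of $F$ converge to those of the Gaussian wave. Since $\E F(x)^2=1$ for every $x$, elliptic estimates make the laws of $F$ tight in $C^\infty(\HH^m)$. So they converge in that space.

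\paragraph{Nodal domains.}
Fix $o\in\HH^m$. By \eqref{eq:sph}, $\omega_\lambda(o,\cdot)$ is negative on the sphere of some radius $r$ around $o$. Consider the event that a function is positive at $o$ and negative on this sphere. It is open, and it has positive probability for the Gaussian wave, by conditioning on a large value at $o$ as in Section~\ref{sec:many}. Hence a fraction of $M_V$ bounded away from zero is covered by nodal domains of $f$ of volume at most $\vol B(o,r)$. There are therefore $\Omega(\vol M_V)$ nodal domains. Since $I$ is compact and the sequence was arbitrary, this bound is uniform over the remaining eigenfunctions. \qed

\end{document}
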